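\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,times}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\cx}{\operatorname{cx}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Lg}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Finiteness of Lefschetz fibrations up to Luttinger surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lefschetz fibrations with a given fiber, base and number of critical points fall into finitely many classes under Luttinger surgery and symplectic deformation. The fiber may be closed of genus at least two. It may also have boundary, in which case the base is a disk and the boundary open book is fixed. This is a symplectic counterpart of the Parshin--Arakelov finiteness theorem. It implies that a planar contact 3-manifold has finitely many minimal fillings up to Luttinger surgery and deformation, although it can have infinitely many up to homeomorphism. We also show that the positive Dehn twist factorizations of a planar mapping class fall into finitely many classes under Hurwitz moves and partial conjugations.
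\end{abstract}

\maketitle

\section{Introduction}

\subsection{Open books and positive factorizations}

Let $\Sigma$ be a compact, connected, oriented surface, and let $\Mod(\Sigma)$ be its mapping class group relative to the boundary. If $\partial\Sigma\neq\emptyset$, each $\Phi\in\Mod(\Sigma)$ determines an open book $(\Sigma,\Phi)$ and hence a closed contact 3-manifold. Every closed contact 3-manifold is obtained from some open book \cite{Giroux}. A \emph{positive factorization} of $\Phi$ is an expression
\begin{equation*}
\Phi=D_{a_{1}}D_{a_{2}}\cdots D_{a_{n}}
\end{equation*}
as a product of right-handed Dehn twists about homotopically nontrivial curves. It defines a Lefschetz fibration over the disk. This is a Stein filling of the contact manifold when the $a_{i}$ are homologically nontrivial \cite{AO,LP}.

Avdek \cite{Avdek} gave algorithms which translate between Dehn twist factorizations and contact surgery diagrams. He showed that diagrams of the same contact manifold differ by Legendrian isotopies and \emph{ribbon moves}, which exchange one factorization of a mapping class for another. Kegel, Stenhede and V\'ertesi \cite{KSV} have since found a complete set of explicit moves. These calculi use twists of both signs, so they do not keep track of fillings. The corresponding 4-dimensional problem is to describe all of the \emph{positive} factorizations of a given mapping class. For planar pages, these account for every minimal filling.

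\begin{thm}[Wendl \cite{Wendl}, Niederkr\"uger--Wendl \cite{NW}]\label{Thm:Wendl}
Let $(M,\xi)$ be supported by an open book $(\Sigma,\Phi)$ with $\Sigma$ planar. Every minimal weak symplectic filling of $(M,\xi)$ is deformation equivalent to the Lefschetz fibration of a positive factorization of $\Phi$.
\end{thm}

There are two standard ways to modify a factorization without changing its length. A \emph{Hurwitz move} replaces $D_{a}D_{b}$ by $D_{D_{a}(b)}D_{a}$, or conversely, and does not change the fibration. A \emph{partial conjugation} replaces a subword $D_{a_{i}}\cdots D_{a_{j}}$ by $D_{h(a_{i})}\cdots D_{h(a_{j})}$, where $h$ commutes with the product of the subword. When $h$ is a Dehn twist about a curve which that product preserves with its orientation, the 4-manifold changes by a Luttinger surgery along a Lagrangian torus \cite{ADK,Auroux:Problems}.

Partial conjugations account for a basic difference between the holomorphic and symplectic categories. By theorems of Parshin \cite{Parshin} and Arakelov \cite{Arakelov}, there are finitely many non-isotrivial holomorphic fibrations of genus $g\geq2$ over a given curve with given critical values. In contrast, twisted fiber sums give infinitely many genus two Lefschetz fibrations over $S^{2}$ with the same number of critical points \cite{OS:Noncomplex}. Finiteness fails even for planar pages. Baykur \cite{Baykur:Planar} recently found planar contact manifolds with infinitely many Stein fillings, and Ozbagci \cite{Ozbagci} found examples in which these fillings are rational homology balls.

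Auroux \cite{Auroux:Problems} asked whether Luttinger surgery explains all such phenomena. Specifically, are factorizations with the same numerical invariants related by partial conjugations, and are the corresponding symplectic manifolds related by Luttinger surgeries? For fibrations, Baykur \cite{Baykur:Inequivalent} showed that there can be arbitrarily many equivalence classes. The general positive results known to us either allow stabilization by fiber sums \cite{Auroux:Stable}, or concern surface bundles whose monodromy is purely pseudo-Anosov \cite{Bowditch,DF}.

\subsection{The finiteness theorem}

We consider Lefschetz fibrations $X\to B$ with fiber $\Sigma$ and $n\geq0$ critical points, none of whose vanishing cycles is null-homotopic. A \emph{type} consists of one of the following sets of data:
\be
\item a closed surface $\Sigma$ of genus at least two, a closed, connected, oriented surface $B$, and the number $n$;
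\item a surface $\Sigma$ with nonempty boundary, the disk $B$, the number $n$, and the monodromy $\Phi\in\Mod(\Sigma)$ along $\partial B$.
\ee
The total space carries a canonical deformation class of symplectic forms. Two symplectic 4-manifolds are \emph{Luttinger equivalent} if they are related by a finite sequence of Luttinger surgeries, deformations and symplectomorphisms.

In Section \ref{Sec:Blocks} we define \emph{block moves}, which change a fibration inside a bundle of subsurfaces of its fibers. They preserve the type, and each is realized by Luttinger surgeries and deformations.

\begin{thm}\label{Thm:Main}
For each type there are finitely many Lefschetz fibrations $X_{1},\dots,X_{s}$ such that every Lefschetz fibration of that type is related to some $X_{i}$ by block moves. In particular, the Lefschetz fibrations of a given type fall into finitely many Luttinger equivalence classes.
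\end{thm}

No assumption is made on the monodromy group. The case $n=0$ covers all surface bundles over a closed surface with fiber of genus at least two.

\subsection{Fillings of planar contact manifolds}

When the page has genus at most one, the number of critical points need not be specified.

\begin{cor}\label{Cor:Fillings}
A planar contact 3-manifold has finitely many minimal weak symplectic fillings up to Luttinger equivalence. The same is true of the Lefschetz fibrations bounding a given open book of genus one.
\end{cor}

\begin{proof}
By Theorems \ref{Thm:Wendl} and \ref{Thm:Main}, it is enough to bound the length of a positive factorization of $\Phi$. We recall the standard homomorphism $\Mod(\Sigma)\to\Z$ which is positive on each twist about a homotopically nontrivial curve.

If $\Sigma$ is planar, cap off all but two boundary components to get a map to $\Mod(S^{1}\times[0,1])=\Z$, and sum over all pairs. If $\Sigma$ has genus one, cap off all but one boundary component, abelianize the resulting three-strand braid group, and sum over all components. In each summand a nonseparating twist has value $1$. A separating twist has value $12$ or $0$, and the value $12$ occurs at least once.
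\end{proof}

For planar pages, block moves can be expressed by the two operations on factorizations described above.

\begin{thm}\label{Thm:Planar}
Let $\Sigma$ be planar and let $\Phi\in\Mod(\Sigma)$. The positive factorizations of $\Phi$ fall into finitely many classes under Hurwitz moves and partial conjugations.
\end{thm}

In the language of \cite{Avdek}, the ribbon moves between positive factorizations of $\Phi$ are generated by these two kinds of conjugation and finitely many further relations.

\begin{rmk}
The examples of \cite{OS:Noncomplex,Baykur:Planar} show that Luttinger surgery cannot be omitted from these statements. It preserves the Euler characteristic, so the two sides of a lantern relation lie in different classes. For the same reason, the contact manifolds with arbitrarily large Stein fillings of \cite{BVHM} show that Corollary \ref{Cor:Fillings} does not extend to all contact 3-manifolds. Our results do not settle Auroux's question for symplectic 4-manifolds without a chosen fibration, since we have no bound on the genus of a Lefschetz pencil in terms of characteristic numbers.
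\end{rmk}

\section{Background and comments on the method}

\subsection{Conventions and strategy}

The \emph{complexity} of a surface of genus $g$ with $b$ boundary components is $\cx=3g-3+b$. A disk, annulus or pair of pants contains finitely many isotopy classes of simple closed curves, so our results are trivial for these fibers. We therefore assume $\cx(\Sigma)\geq1$. A quantity is \emph{bounded} if it has an upper bound depending only on the type and on the constants named in the statement being proved.

We measure the monodromy of a fibration by its subsurface projections, and make these bounded one complexity at a time, starting with $\Sigma$ and ending with annuli. At each stage the subsurfaces with large projections assemble into disjoint blocks in $X$ (Section \ref{Sec:Proof}). Each block is then simplified using only the curve graph of its fiber (Section \ref{Sec:Short}).

The argument for a single block adapts the shortening method for surface groups mapping to hyperbolic groups, due to Ol'shanskii \cite{Olshanskii} and, in greater generality, Rips and Sela \cite{RS}. Bowditch \cite{Bowditch} and Dahmani--Fujiwara \cite{DF} used the curve graph of $\Sigma$ to prove finiteness in the purely pseudo-Anosov case. Treating commuting directions one at a time has precedents in the work of Diekert--Muscholl on right-angled Artin groups \cite{DM} and in Sela's higher rank JSJ theory \cite{Sela}.

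\subsection{Compatible symplectic forms}

Let $\pi:X\to B$ be a Lefschetz fibration, with at most one critical point in each fiber. We write $B^{\circ}$ for the complement of small open disks about the critical values. If $\partial\Sigma\neq\emptyset$, the \emph{horizontal boundary} of $X$ is identified with $B\times\partial\Sigma$.

A symplectic form is \emph{compatible} with $\pi$ if it has the form
\begin{equation*}
\omega=\Omega+t\,\pi^{*}\omega_{B},\qquad t\gg0.
\end{equation*}
Here $\omega_{B}$ is an area form, and $\Omega$ is a closed 2-form which is positive on the fibers, K\"ahler near the critical points, and pulled back from $\Sigma$ near the horizontal boundary. Compatible forms exist and are unique up to deformation \cite{GS,Gompf}. If $\partial X\neq\emptyset$ they are weak fillings of the contact structure on the boundary \cite{LVW}, and all of our deformations are through weak fillings.

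The Thurston--Gompf construction \cite[Theorem 10.2.18]{GS} corrects a closed form by patching local primitives with a partition of unity on $B$. Taking these primitives to be zero where no correction is needed gives the following relative statement.

\begin{lemma}\label{Lemma:TG}
Let $\Omega_{0}$ be a closed 2-form on $X$ which has positive integral over each irreducible component of each fiber, and is pulled back from an area form near the horizontal boundary. Suppose that $\Omega_{0}$ is positive on the fibers over a compact set $Q$ of regular values. Then there is a compatible form with $\Omega=\Omega_{0}$ over a neighborhood of $Q$.
\end{lemma}

\subsection{Luttinger surgery}

Near a Lagrangian torus there are coordinates $\theta_{1},\theta_{2}\in\mathbb{R}/\Z$ and $p_{1},p_{2}$ in which $\omega=\sum dp_{i}\wedge d\theta_{i}$. A \emph{Luttinger surgery} \cite{Luttinger,ADK} cuts the manifold along the hypersurface $\{p_{2}=0,\ |p_{1}|\leq\epsilon\}$ and reglues by
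\begin{equation}\label{Eq:Luttinger}
(\theta_{1},\theta_{2},p_{1})\mapsto(\theta_{1}\pm\chi(p_{1}),\theta_{2},p_{1}).
\end{equation}
Here $\chi$ equals $0$ near $-\epsilon$ and $1$ near $\epsilon$. The result is again symplectic.

\subsection{Subsurface projections}

A \emph{domain} is the isotopy class of either a connected essential subsurface $W\subseteq\Sigma$ with $\cx(W)\geq1$, or an annulus about an essential nonperipheral curve. Its \emph{level} is $\cx(W)$ in the first case and $0$ in the second. For an annulus, $\partial W$ denotes the core curve when it appears in a projection.

Each domain has a curve graph $\C(W)$. A curve \emph{cuts} $W$ if its subsurface projection $\pi_{W}$ to $\C(W)$ is nonempty \cite{MM2}. We write $d_{W}(\alpha,\beta)$ for the diameter of $\pi_{W}(\alpha)\cup\pi_{W}(\beta)$. Two distinct domains are either disjoint, or nested, or \emph{overlap}, meaning that the boundary of each cuts the other. Distinct domains of the same level are never nested.

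Fix a finite set of curves $\mu_{0}$ which fills $\Sigma$. By a \emph{marking} we mean an image of $\mu_{0}$ under $\Mod(\Sigma)$. We use the following facts, for a constant $c$ depending only on $\Sigma$ and $\mu_{0}$. The fifth is Behrstock's inequality \cite{Behrstock}. For the others see Masur--Minsky \cite{MM1,MM2} and \cite{BKMM}.

\be
\item[(P1)] For non-annular $W$, the graph $\C(W)$ is Gromov hyperbolic, and curves with bounded intersection number are a bounded distance apart. There is $\tau>0$ such that $d(a,u^{m}a)\geq\tau|m|$ for every curve $a$ and every pseudo-Anosov map $u$ of $W$.
\item[(P2)] For an annulus $W$ with Dehn twist $D$, each orbit $\{D^{m}p\}$ is $c$-dense in $\C(W)$, and $d(p,D^{m}p)$ differs from $|m|$ by at most $c$.
\item[(P3)] The projection of a marking or a multicurve has diameter at most $c$. A mapping class supported in a domain distinct and disjoint from $W$ moves each vertex of $\C(W)$ by at most $c$.
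\item[(P4)] Let $W$ be properly nested in $V$. Let $\alpha,\beta$ be markings, or curves in $V$ which cut $W$. If $d_{W}(\alpha,\beta)>c$, then every geodesic in $\C(V)$ from $\pi_{V}(\alpha)$ to $\pi_{V}(\beta)$ has a vertex which does not cut $W$.
\item[(P5)] If $V$ and $W$ overlap and $\alpha$ is a marking or multicurve cutting both, then $d_{V}(\alpha,\partial W)\leq c$ or $d_{W}(\alpha,\partial V)\leq c$.
\item[(P6)] For each $g\in\Mod(\Sigma)$, the number $\sup_{W}d_{W}(\mu_{0},g\mu_{0})$ is finite. Modulo twists about $\partial\Sigma$, there are only finitely many $g$ for which it lies below a given bound.
\ee

\section{Block moves}\label{Sec:Blocks}

\subsection{Blocks and their modifications}

Isotopy classes of curves and domains in the fibers of $X$ can be transported along paths in $B^{\circ}$.

\begin{defn}\label{Def:Block}
Let $F$ be a compact oriented surface without closed components, and let $j$ be an orientation preserving immersion of $F$ in the interior of $B^{\circ}$. A \emph{block system} over $F$ assigns to each $x\in F$ a domain $U_{x}$ in the fiber over $j(x)$, so that
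\be
\item $U_{x}$ is locally constant in $x$, and
\item if $x\neq y$ and $j(x)=j(y)$, then $U_{x}$ and $U_{y}$ are distinct and disjoint.
\ee
\end{defn}

Choose hyperbolic metrics on the fibers over $B^{\circ}$. Represent an annulus by a thin collar of a geodesic. Represent any other domain by a geodesic subsurface with slightly wider boundary collars removed. The domains $U_{x}$ then form a bundle over $F$ which is \emph{embedded} in the interior of $X$. The part over a component of $F$ is called a \emph{block}.

Let $Y\to F$ be a block with fiber $U$. There are two kinds of \emph{block moves} on $Y$.

\step{Horizontal moves.} Suppose that $U$ is not an annulus. The boundary circles of the fibers of $Y$ are parameterized by a finite cover $\widehat{F}\to F$. Their union $N$ is an oriented circle bundle over $\widehat{F}$, so we may choose a trivialization $N=\widehat{F}\times S^{1}$. Call a diffeomorphism $f$ of $F$ \emph{liftable} if it is the identity near $\partial F$ and has a lift $\hat{f}$ which is the identity near $\partial\widehat{F}$. Given such an $f$, remove $Y$ from $X$ and glue it back by $\hat{f}\times\mathrm{id}$ along $N$. Composing the projection $Y\to F$ with $f$ makes the result a fibration over $B$.

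The new transport in $Y$ along a path $f(\alpha)$ is the old transport along $\alpha$. The liftable classes have finite index in $\Mod(F)$, since they form a stabilizer for the action on the finite set of covers of a given degree with prescribed restriction to $\partial F$.

\step{Vertical moves.} Let $\gamma$ be a simple closed curve in the interior of $F$. Suppose that the monodromy of $Y$ along $\gamma$ is freely isotopic to a periodic diffeomorphism $u$, and identify $N=Y|_{\gamma}$ with the mapping torus of $u$. Let $H_{u}$ be the group of orientation preserving diffeomorphisms of $U$ which commute with $u$, are the identity near $\partial U$, and preserve each non-free orbit of $\langle u\rangle$. Given $h\in H_{u}$, cut $X$ along $N$ and reglue by $h$ in each fiber.

\medskip
Neither move changes anything outside $Y$, or in the part of $Y$ near $\partial F$. The result is a Lefschetz fibration of the same type, with a block system over the same immersed surface. The inverse of a block move is a block move.

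For example, if $U=\Sigma$ and $u$ is the identity, a vertical move changes the gluing map of a fiber sum. If $U$ is an annulus, we may always take $u$ to be the identity or an involution reversing the core. In either case $H_{u}$ contains a representative of the square of the Dehn twist, obtained by twisting once on each side of the core.

\subsection{Block moves as Luttinger surgeries}

Let $N$ be a compact cooriented hypersurface in the interior of a symplectic 4-manifold $(X,\omega)$. Let $\psi$ be an orientation preserving diffeomorphism of $N$ which preserves $\omega|_{N}$ and is the identity near $\partial N$. By the coisotropic neighborhood theorem, cutting along $N$ and regluing by $\psi$ gives a symplectic manifold $X_{\psi}$. An isotopy of $\psi$ through such maps changes $X_{\psi}$ by a deformation supported near $N$.

\begin{lemma}\label{Lemma:Seifert}
Suppose that $N$ has a locally free circle action whose orbits are tangent to $\ker(\omega|_{N})$. Suppose that $\psi$ is equivariant and preserves each component and each exceptional orbit. Then $X_{\psi}$ is Luttinger equivalent to $X$.
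\end{lemma}

\begin{proof}
The form $\omega|_{N}$ descends to an area form on the orbifold $O=N/S^{1}$. Over an annulus in the regular part of $O$ there are coordinates $(\theta_{1},\theta_{2},p_{1})$ in which $\omega|_{N}=dp_{1}\wedge d\theta_{1}$ and the circle rotates $\theta_{2}$. Formula \eqref{Eq:Luttinger} then defines an equivariant diffeomorphism of $N$, which we call an \emph{elementary twist}.

We claim that $\psi$ is isotopic, through maps satisfying the hypotheses, to a product of elementary twists. The mapping class group of $O$ fixing the boundary and the cone points is generated by Dehn twists. By Moser's argument, isotopies of $O$ between area preserving maps may be taken to preserve area, and they lift to equivariant isotopies of $N$. We may therefore assume that $\psi$ covers the identity. It is then given by a function $O\to S^{1}$ which is trivial near $\partial O$. This function is homotopic to a product of functions, each supported in an annulus and winding once across it. Each factor is the quotient of two elementary twists, defined using the coordinates $(\theta_{1},\theta_{2})$ and $(\theta_{1},\theta_{2}+\theta_{1})$. This proves the claim.

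A neighborhood of $N$ has the form $N\times(-\epsilon,\epsilon)$ with $\omega=\omega|_{N}+d(s\alpha)$, where $\alpha$ is an invariant connection form and $s$ is the second coordinate. The torus over a curve in $O$ is Lagrangian in every level $N\times\{s\}$. Performing the elementary twists in distinct levels is thus a collection of Luttinger surgeries on disjoint tori. Bringing the levels together deforms the result to $X_{\psi}$.
\end{proof}

\begin{prop}\label{Prop:Luttinger}
Lefschetz fibrations which differ by a block move are Luttinger equivalent.
\end{prop}

\begin{proof}
Let $N$ be the hypersurface in the definition of the move. It has a circle action, given by rotation of the $S^{1}$ factor for a horizontal move and by the suspension flow of $u$ for a vertical move. We construct a compatible form to which Lemma \ref{Lemma:Seifert} applies.

\step{Step 1 (Metrics on the fibers).} Choose hyperbolic metrics on the fibers over $B^{\circ}$ in which the components of $\partial\Sigma$ are geodesics of length one. For a horizontal move, require also that the geodesics homotopic to the components of $\partial U_{x}$ have length one for all $x\in F$. For a vertical move, require that for $x$ near $\gamma$ the domain $U_{x}$ carries a fixed $u$-invariant hyperbolic structure with boundary geodesics of length one. If $U$ is an annulus, this last condition means that its core has length one.

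Over any point of $B^{\circ}$, these conditions concern disjoint domains and assign the same length to all of their boundary curves. In Fenchel--Nielsen coordinates they define a nonempty contractible subset of Teichm\"uller space. The metrics can therefore be constructed cell by cell. After a fiberwise isotopy they are locally constant near the horizontal boundary, and also near $N$, in the product charts given by $\widehat{F}\times S^{1}$ or by the mapping torus of $u$.

\step{Step 2 (The symplectic form).} The tangent bundle along the fibers extends over the critical points as a complex line bundle. Choose a unitary connection on it which restricts to the Levi-Civita connection on each fiber over $B^{\circ}$, and which is the product connection in the charts of Step 1. Let $\Omega_{0}$ be its curvature form, normalized to restrict to the area form on these fibers. In the product charts $\Omega_{0}$ is pulled back from the fiber.

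The integral of $\Omega_{0}$ over an irreducible component of a singular fiber is $-2\pi$ times the Euler characteristic of the corresponding component of $\Sigma$ cut along the vanishing cycle. This is positive unless that component is an annulus adjacent to $\partial\Sigma$. We make it positive in that case too, by adding the pullback of a nonnegative 2-form supported very close to $\partial\Sigma$.

Lemma \ref{Lemma:TG} now gives a compatible form $\omega=\Omega+t\pi^{*}\omega_{B}$ with $\Omega=\Omega_{0}$ near $N$. For a horizontal move $\omega|_{N}=t\pi^{*}\omega_{B}$, and for a vertical move $\omega|_{N}=\Omega|_{N}$. In both cases the kernel is tangent to the circle action.

\step{Step 3 (Regluing).} By Moser's argument we may assume that $f$ preserves $j^{*}\omega_{B}$, or that $h$ preserves the invariant area form on $U$. The gluing map, extended as a product to a neighborhood of $N$, then preserves both $\Omega$ and $\pi^{*}\omega_{B}$. For a horizontal move, the new projection pulls $\omega_{B}$ back to the same form as the old one. Hence the symplectic form on the reglued manifold is compatible with the new fibration, and Lemma \ref{Lemma:Seifert} completes the proof.
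\end{proof}

\subsection{Block moves as partial conjugations}

\begin{prop}\label{Prop:Planar}
If $\Sigma$ is planar, a block move changes a positive factorization by Hurwitz moves and partial conjugations.
\end{prop}

\begin{proof}
A domain $U$ partitions the components of $\partial\Sigma$ according to the complementary component in which they lie. For $g\in\Mod(\Sigma)$, the domain $gU$ gives the same partition. Distinct disjoint domains give different partitions. Since the fibers of a block all lie in one orbit, Definition \ref{Def:Block}(2) shows that the base $F$ of a block is embedded in $B^{\circ}$.

The monodromy preserves each part of the partition, so it does not permute the components of $\partial U$. Thus every Dehn twist of $F$ is liftable, and a horizontal move is a composition of moves for which $f$ is a Dehn twist or its inverse.

It remains to consider a move supported over an annular neighborhood of a simple closed curve $\gamma\subset B^{\circ}$. After Hurwitz moves, $\gamma$ encloses the critical values belonging to a subword of the factorization. The fibrations on the two sides of $\gamma$ are unchanged, and only their identification over $\gamma$ is altered. This conjugates the subword by a mapping class which commutes with its product.
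\end{proof}

\section{Shortening a block}\label{Sec:Short}

Let $Y\to F$ be a block with fiber $U$. A \emph{label} at $x\in F$ is a vertex of $\C(U_{x})$. The \emph{length} of a path between labeled points is the distance between the two labels, after one has been transported along the path. Length depends only on the homotopy class of the path relative to its ends, and it is subadditive. Labels on $\partial F$ are unaffected by block moves.

\begin{prop}\label{Prop:Short}
Suppose that $F$ is divided into at most $m$ polygons, each with at most six sides, and that all vertices lie on $\partial F$ and are labeled. If every edge in $\partial F$ has length at most $L$, then after finitely many block moves on $Y$ every edge has length bounded in terms of $\Sigma$, $m$ and $L$.
\end{prop}

\subsection{Curves which are almost fixed}

\begin{lemma}\label{Lemma:Fixed}
Let $U$ be a non-annular domain. For each $R$ there is an $R'$ with the following property. Let $u$ be an orientation preserving diffeomorphism of $U$ which moves two vertices $a,b\in\C(U)$ by at most $R$.
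\be
\item If the free isotopy class of $u$ has infinite order, then $d(a,u^{l}b)\leq R'$ for some $l\in\Z$.
\item If $u$ is periodic, then $d(a,hb)\leq R'$ for some $h\in H_{u}$.
\ee
\end{lemma}

Part (2) is related to Tao's work on finite order mapping classes \cite{Tao}. We prove it by a surgery argument in the style of \cite{HPW}.

\begin{proof}
If $u$ is pseudo-Anosov, the $\langle u\rangle$-orbits of $a$ and $b$ are quasigeodesics with bounded constants, by (P1). They are a finite Hausdorff distance apart, so by hyperbolicity that distance is bounded.

Suppose that $u$ is reducible of infinite order. A bounded power of $u$ either is pseudo-Anosov on a proper domain $W\subset U$, or is a multitwist which twists nontrivially about the core of an annulus $W$. By (P1)--(P3), there is a bounded $q$ with $d_{W}(v,u^{q}v)>c$ for every curve $v$ cutting $W$. By (P4), both $a$ and $b$ lie within $qR$ of curves which do not cut $W$. So $d(a,b)$ is bounded, and we take $l=0$.

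Now let $u$ be periodic. There are finitely many conjugacy classes of such maps, so we may fix $u$. Give the interior of $U$ a $u$-invariant complete hyperbolic metric of finite area. Call a curve \emph{tame} if it is homotopic to a closed edge path of bounded length in a $u$-invariant embedded graph with a bounded number of edges. The bounds meant here are the ones produced below, and depend only on $U$.

The images of such graphs in $U/\langle u\rangle$ fall into finitely many orbits under diffeomorphisms fixing the boundary and the cone points. A finite index subgroup of these diffeomorphisms lifts to $H_{u}$. Hence there are finitely many $H_{u}$-orbits of tame curves. It therefore suffices to show that $a$, and likewise $b$, is a bounded distance from a tame curve.

We first make an observation. Let $I$ and $J$ be subarcs of distinct simple closed geodesics which meet in three or four points. Then $I\cup J$ does not lie in a disk, since geodesics form no bigons. It does not lie in a once-punctured disk either. Indeed, if the puncture corresponds to $z\mapsto z+1$ in the upper half plane, then lifts of simple closed geodesics are semicircles of diameter at most one. Such a semicircle meets at most two translates of another. So a regular neighborhood of $I\cup J$ contains an essential nonperipheral simple closed curve $v(I,J)$. Up to homeomorphism there are finitely many such graphs in $U$, so we may take $v(I,J)$ to be homotopic to an edge path of bounded length.

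Realize $a$ as a geodesic. If it meets each of its other $\langle u\rangle$-translates at most twice, then it is tame. Otherwise, grow a subarc $I\subset a$ from a generic point until, for the first time, it meets a translate $J=u^{i}I$ with $u^{i}a\neq a$ in at least three points. At that moment $I$ crosses each of its translates at most four times. Thus $v(I,J)$ is tame.

Let $a=a_{0},a_{1},\dots,a_{r}=u^{i}a$ be a geodesic in $\C(U)$. Its length $r$ is bounded. Let $s\geq1$ be the largest index for which $a_{s}$ meets $I$ at most twice. Such an index exists because adjacent curves meet at most twice, and $s<r$. For $s<l<r$ choose a subarc $J_{l}\subset a_{l}$ meeting $I$ exactly three times, and put $J_{r}=J$.

The curves $v(I,J_{l})$ and $v(I,J_{l+1})$ are edge paths of bounded length in the graph $I\cup J_{l}\cup J_{l+1}$, so their intersection number is bounded. The intersection number of $a_{s}$ with $v(I,J_{s+1})$ is bounded too. By (P1), the distance from $v(I,J)$ to $a_{s}$, and hence to $a$, is bounded.
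\end{proof}

\subsection{The proof of Proposition \ref{Prop:Short}}

\begin{proof}
There are finitely many possibilities for the topological type of $U$, the surface $F$ with its polygons, and the cover $\widehat{F}$. We may therefore regard them as fixed.

\step{Step 1 (Annular blocks).} Suppose that $U$ is an annulus, with Dehn twist $D$. Orient the edges. For an interior edge $e$ with transported labels $p$ and $q$, use (P2) to choose an integer $\nu(e)$ with $d(D^{\nu(e)}p,q)\leq c$. Put $\nu(e)=0$ for edges in $\partial F$.

Transport preserves the orientation of the fiber, so it commutes with $D$. By (P2), the sum of $\nu$ around each polygon is bounded. There are thus finitely many possibilities for the coboundary of $\nu$. Consequently $\nu$ is a bounded distance from an integral cocycle vanishing on $\partial F$, and hence from twice such a cocycle, say $2\eta$.

All vertices lie on $\partial F$, so $\eta$ is given by intersection with a union of disjoint oriented simple closed curves. Perform a vertical move by $D^{\pm2}$ along each of these curves, with signs chosen to replace $\nu$ by $\nu-2\eta$. All edges then have bounded length.

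\step{Step 2 (A shortest spine).} From now on $U$ is not an annulus. A \emph{spine} is an embedded graph $\Gamma\subset F$ such that
\be
\item $\Gamma$ contains $\partial F$, and its vertices on $\partial F$ are the given ones,
\item the remaining vertices are labeled and have valence at least three, and
\item $F\setminus\Gamma$ is a single open disk.
\ee
The number of edges of a spine is bounded. Among all blocks obtainable from $Y$ by vertical moves, and all spines, choose a pair for which the total length of the edges is least. Allowing interior vertices of valence one or two would not lower this minimum, since they can be pruned or erased. We claim that the minimum is bounded.

Choose a geodesic in the curve graph for each edge, and use it to parameterize that edge. Cutting $F$ along $\Gamma$ and trivializing over the resulting disk gives a closed geodesic polygon in $\C(U)$ with a bounded number of sides. Each interior edge of $\Gamma$ contributes two sides.

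By hyperbolicity, the polygon is approximated with bounded additive error by a closed path in a tree. Such a path crosses each segment equally often in the two directions. Hence there is a bounded integer $\delta$ with the following property. For any $\Lambda$, if some edge is sufficiently long in terms of $\Lambda$, then two distinct sides $\sigma$ and $\sigma'$ contain segments of length $\Lambda$ which stay within $\delta$ of each other and are traversed in opposite directions.

Fix an even integer $\Lambda>L+4\delta+R'$, where $R'$ comes from Lemma \ref{Lemma:Fixed} with $R=2\delta$. Suppose that such segments exist. Since $\Lambda>L$, both sides come from interior edges. We derive a contradiction in the next two steps.

\step{Step 3 (Sides from different edges).} Suppose that $\sigma$ and $\sigma'$ come from edges $e\neq e'$. Join the midpoints of the two segments by a chord of the disk. Label its ends by the corresponding vertices of the geodesics, so that the chord has length at most $\delta$.

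The chord divides the disk in two, and divides $e$ into two parts of length at least $\Lambda/2$. The two parts of $\sigma$ border different disks, while the other side coming from $e$ borders just one. So one of the parts of $e$ is adjacent to both disks. Deleting it restores condition (3) and gives a shorter spine, which is a contradiction.

\step{Step 4 (Sides from the same edge).} Suppose that $\sigma$ and $\sigma'$ both come from $e$. An arc in the disk joining corresponding points of these sides closes up to a simple closed curve $\gamma$, which meets $\Gamma$ exactly once. Let $u$ be the monodromy along $\gamma$, oriented so that $\sigma'$ is the image of $\sigma$ under $u$. Since $F$ is orientable, the boundary of the disk runs over $e$ once in each direction. Hence there is an integer $s_{0}$ such that
\begin{equation*}
d\big(\sigma(s),\,u\sigma(s+s_{0})\big)\leq\delta
\end{equation*}
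for all $s$ in an interval of length $\Lambda$.

Suppose first that $|s_{0}|>\delta$. For an $s$ in the interior of this interval, add the chord from $\sigma(s)$ to $u\sigma(s+s_{0})$. The part of $e$ between the parameters $s$ and $s+s_{0}$ is adjacent to both of the resulting disks. Deleting it gives a shorter spine.

Suppose instead that $|s_{0}|\leq\delta$. Then $u$ moves the endpoints $a$ and $b$ of our segment of $\sigma$ by at most $2\delta$. Let $p,a,b,q$ occur in this order on $\sigma$, where $p$ and $q$ are its ends. Lemma \ref{Lemma:Fixed} gives a map $h$ with $d(a,hb)\leq R'$, and so
\begin{equation*}
d(p,hq)\leq d(p,a)+R'+d(b,q)=d(p,q)-\Lambda+R'<d(p,q).
\end{equation*}
If $u$ has infinite order, then $h$ is a power of $u$, and we apply the corresponding power of the Dehn twist about $\gamma$ to the spine. If $u$ has finite order, we represent it by a periodic map. Then $h\in H_{u}$, and we perform the corresponding vertical move along $\gamma$. In both cases the length of $e$ becomes $d(p,hq)$ and no other edge is affected. This contradicts minimality and proves the claim of Step 2.

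\step{Step 5 (Returning to the original edges).} There are finitely many unlabeled spines up to the action of $\Mod(F)$. Hence there are finitely many up to the action of the liftable subgroup. Fix representatives, and choose a liftable $f$ carrying $\Gamma$ to one of them. After the horizontal move defined by $f$, this representative is a spine whose edges have bounded length. Each edge of the original polygons is homotopic to a path with a bounded number of edges in the representative, so it too has bounded length.
\end{proof}

\section{Blocks from large projections}\label{Sec:Proof}

\subsection{Ordering the large domains}

The following lemma collects standard consequences of (P4) and (P5). The relation in its second part is the time order of \cite{MM2,BKMM}.

\begin{lemma}\label{Lemma:Large}
Let $K\geq10c$, and let $\mu,\mu'$ be markings with $d_{V}(\mu,\mu')\leq K$ for all domains $V$ of level greater than $k$. Let $\Lg$ be the set of domains $W$ of level $k$ with $d_{W}(\mu,\mu')>K$.
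\be
\item The cardinality of $\Lg$ is bounded in terms of $K$.
\item For overlapping $V,W\in\Lg$, write $V\prec W$ if $d_{V}(\mu,\partial W)>c$. Exactly one of $V\prec W$ and $W\prec V$ holds, and $\prec$ is transitive. If $V\prec W$, then
\begin{equation*}
d_{W}(\mu,\partial V)\leq c,\qquad d_{V}(\mu',\partial W)\leq c,\qquad d_{W}(\mu',\partial V)>c.
\end{equation*}
\item If $W\in\Lg$ and $\partial W$ cuts a domain $V$, then $d_{V}(\mu,\partial W)\leq d_{V}(\mu,\mu')+3c$.
\ee
\end{lemma}

\begin{proof}
(1) Let $V$ have level greater than $k$, and fix a geodesic from $\pi_{V}(\mu)$ to $\pi_{V}(\mu')$. By (P4), each $W\in\Lg$ nested in $V$ either is the annulus about one of its at most $K+1$ vertices, or lies in a complementary component of such a vertex. Starting with $V=\Sigma$ and descending gives $|\Lg|\leq(3K+3)^{\cx(\Sigma)}$.

(2) Since $V\in\Lg$, at least one of the two markings is more than $c$ from $\partial W$ in $\C(V)$. The same holds with $V$ and $W$ exchanged. By (P5), neither marking has both properties. This proves everything except transitivity.

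Let $U\prec V\prec W$. Then $d_{V}(\partial U,\partial W)>K-2c>c$, so $\partial U$ and $\partial W$ intersect by (P3), and $U$ overlaps $W$. By (P5) we have $d_{W}(\partial U,\partial V)\leq c$, and so $d_{W}(\mu,\partial U)\leq2c$. Hence $d_{W}(\mu',\partial U)>c$, which excludes $W\prec U$.

(3) If $V$ overlaps $W$, one of the markings is more than $c$ from $\partial V$ in $\C(W)$. By (P5) it is within $c$ of $\partial W$ in $\C(V)$. Otherwise $W$ is properly nested in $V$. By (P4), a geodesic between the projections of the markings has a vertex disjoint from $\partial W$, and we apply (P3).
\end{proof}

The next lemma shows that large projections can be undone separately, without losing control of the projections at higher levels. No bound is assumed or obtained at levels below $k$.

\begin{lemma}\label{Lemma:Undo}
In the notation of Lemma \ref{Lemma:Large}, list $\Lg$ as $W_{1},\dots,W_{r}$ in an order extending $\prec$. Let $h_{i}$ be a mapping class supported in $W_{i}$ with $d_{W_{i}}(\mu,h_{i}\mu')\leq L$. Then
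\begin{equation*}
d_{V}(\mu,\,h_{1}h_{2}\cdots h_{r}\mu')
\end{equation*}
is bounded in terms of $K$ and $L$, for all domains $V$ of level at least $k$.
\end{lemma}

\begin{proof}
Consider tuples $b=(b_{V})$ of nonempty subsets $b_{V}\subset\C(V)$, indexed by the domains of level at least $k$. Put
\begin{equation*}
\rho(b,b')=\sup_{V}\operatorname{diam}(b_{V}\cup b'_{V}).
\end{equation*}
This satisfies the triangle inequality and is invariant under the natural action of $\Mod(\Sigma)$. For $0\leq i\leq r$, let $b^{i}_{V}$ be $\pi_{V}(\mu')$ if $V\in\{W_{1},\dots,W_{i}\}$, and $\pi_{V}(\mu)$ otherwise. Then $b^{0}$ is the tuple of projections of $\mu$, and $b^{r}$ is within $K$ of the tuple of projections of $\mu'$. Since $r$ is bounded and
\begin{equation*}
\rho(b^{0},h_{1}\cdots h_{r}b^{r})\leq\sum_{i=1}^{r}\rho(b^{i-1},h_{i}b^{i}),
\end{equation*}
it suffices to bound each summand. Note that $b^{i-1}$ and $b^{i}$ differ only in the coordinate $W_{i}$.

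The coordinate $V=W_{i}$ contributes at most $L$. Any other $V$ which is not cut by $\partial W_{i}$ is disjoint from $W_{i}$, because its level is at least $k$. It contributes a bounded amount by (P3).

Finally, consider the domains $V$ cut by $\partial W_{i}$. For each of them, $b^{i}_{V}$ is within $K+3c$ of $\pi_{V}(\partial W_{i})$. If $V\notin\Lg$, this is Lemma \ref{Lemma:Large}(3). If $V=W_{l}$, then $V$ overlaps $W_{i}$, and it follows from Lemma \ref{Lemma:Large}(2), using $\mu'$ when $l<i$ and $\mu$ when $l>i$. The map $h_{i}$ fixes $\partial W_{i}$, so it permutes these domains and preserves the tuple $(\pi_{V}(\partial W_{i}))$. Therefore $(h_{i}b^{i})_{V}$ is also within $K+3c$ of $\pi_{V}(\partial W_{i})$. These coordinates contribute at most $2K+6c$.
\end{proof}

\subsection{The proofs of Theorems \ref{Thm:Main} and \ref{Thm:Planar}}

Fix a type. We may assume that all fibrations of this type have the same critical values. Fix a decomposition of $B^{\circ}$ into triangles, with identifications among sides and vertices allowed, in which each boundary circle is a single edge. Orient the edges.

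Given a fibration $X$, identify the fiber over each vertex with $\Sigma$. At the vertex on $\partial B$, if there is one, use the given identification, for which the monodromy is $\Phi$. There are finitely many conjugacy classes of Dehn twists. So we can choose the other identifications in such a way that the monodromies of all boundary edges belong to a finite set depending only on the type.

Place the marking $\mu_{0}$ in the fiber over each vertex. Trivializing over an edge $e$ then gives an initial marking $\mu_{e}$ and a terminal marking $\mu'_{e}$. Define
\begin{equation*}
\|X\|_{k}=\sup\{\,d_{V}(\mu_{e},\mu'_{e})\ :\ e\text{ is an edge and }V\text{ has level at least }k\,\},
\end{equation*}
with $\|X\|_{k}=0$ for $k>\cx(\Sigma)$.

\begin{prop}\label{Prop:Induction}
Let $0\leq k\leq\cx(\Sigma)$. For each $K$ there is a $K'$ with the following property. Any fibration $X$ of the given type with $\|X\|_{k+1}\leq K$ can be changed to a fibration $X'$ with $\|X'\|_{k}\leq K'$, by block moves supported away from the vertices and from $\partial B^{\circ}$.
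\end{prop}

\begin{proof}
Increase $K$ so that it is at least $10c$ and bounds all projections along the boundary edges. This is possible by (P6). For an edge $e$, let $\Lg(e)$ be the set given by Lemma \ref{Lemma:Large} for $\mu_{e}$ and $\mu'_{e}$. It has bounded cardinality, and it is empty if $e\subset\partial B^{\circ}$.

\step{Step 1 (The immersed surface).} In the interior of each edge $e$, choose disjoint closed arcs indexed by $\Lg(e)$, in an order extending $\prec$.

View each triangle as a round disk with three vertices on its boundary, and trivialize $X$ over it. For each domain $W$ which indexes an arc on one of its sides, take the convex hull of all arcs indexed by $W$. There are at most three such arcs. The hull is thus a polygon with at most six sides, which are alternately arcs and chords.

Each arc belongs to two polygons, one on each side of its edge. Glue the polygons along these arcs and smooth the corners. The result is a compact surface $F$, made of a bounded number of polygons and immersed in the interior of $B^{\circ}$ away from the vertices. Its boundary is the union of the chords. The domains indexing the polygons give a locally constant family $U_{x}$ over $F$.

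\step{Step 2 (The block system).} To verify Definition \ref{Def:Block}(2), we must show that overlapping domains $V$ and $W$ have disjoint polygons in any given triangle.

Call a vertex of the triangle \emph{$V$-far} if its marking $\mu$ satisfies $d_{V}(\mu,\partial W)>c$, and \emph{$W$-far} if $d_{W}(\mu,\partial V)>c$. By (P5), no vertex is both. A side carrying a $V$-arc has a $V$-far endpoint, and similarly for $W$. If a side carries both arcs, then by Lemma \ref{Lemma:Large}(2) the $V$-arc is the one nearer to the $V$-far endpoint.

We can therefore slide all $V$-arcs to $V$-far vertices, and all $W$-arcs to $W$-far vertices, without moving an arc of one kind past an arc of the other. Two disjoint subsets of a set of three points on a circle are unlinked. Hence the $V$-arcs and the $W$-arcs are unlinked, and their convex hulls are disjoint.

\step{Step 3 (Labels and shortening).} For the arc of $e$ indexed by $W$, label the initial point by a vertex of $\pi_{W}(\mu_{e})$ and the terminal point by a vertex of $\pi_{W}(\mu'_{e})$. This labels all vertices of $F$.

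Consider a chord of a polygon indexed by $W$. The labels at its ends are projections of the markings at two vertices of the triangle. These vertices are joined by at most two sides, neither of which carries a $W$-arc. So the chord has length at most $2K$.

Apply Proposition \ref{Prop:Short} to each block in turn. The blocks are disjoint in $X$, so moves on one do not affect the others. We obtain a fibration $X'$ in which every arc has bounded length.

\step{Step 4 (The new monodromy).} Let $W_{1},\dots,W_{r}$ index the arcs along an edge $e$, in order. Over $e$, the fibrations $X$ and $X'$ agree except inside $W_{i}$ over the interior of the $i$th arc. In the old trivialization over $e$, the new transport backwards across this arc is therefore a mapping class $h_{i}$ supported in $W_{i}$. The terminal marking, transported to the initial point of $e$, is now $h_{1}\cdots h_{r}\mu'_{e}$.

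By Step 3, the distances $d_{W_{i}}(\mu_{e},h_{i}\mu'_{e})$ are bounded. Lemma \ref{Lemma:Undo} now bounds $\|X'\|_{k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Apply Proposition \ref{Prop:Induction} for $k=\cx(\Sigma),\dots,1,0$. This changes any fibration of the given type to one for which $\|X\|_{0}$ is bounded by a constant depending only on the type. By (P6), there are then finitely many possibilities for the transport along each edge, modulo twists about $\partial\Sigma$.

If $\Sigma$ is closed, this leaves finitely many monodromy representations of $\pi_{1}(B^{\circ})$. If $\Sigma$ has boundary, fix a system of vanishing paths in the disk. Each vanishing cycle is the image of one of finitely many curves under a fixed word in the edge transports. Boundary twists act trivially on curves, so only finitely many factorizations of $\Phi$ remain.

In both cases the monodromy determines the fibration \cite{Kas,Matsumoto}. This proves the first assertion of the theorem. The second follows from Proposition \ref{Prop:Luttinger}.
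\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Planar}]
By the proof of Corollary \ref{Cor:Fillings}, the positive factorizations of $\Phi$ have only finitely many lengths. For each length, apply Theorem \ref{Thm:Main} and Proposition \ref{Prop:Planar}.
\end{proof}

\end{document}
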